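\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{A Fefferman theorem for bilinear Fourier multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $n\geq2$, the characteristic function of the unit ball of $\R^{2n}$ is not a bilinear Fourier multiplier from $L^p\times L^q$ to $L^r$ for any $1\leq p,q\leq\infty$ with $\frac1p+\frac1q=\frac1r$. This settles the local $L^2$ case left open by Diestel and Grafakos. The same conclusion holds for every convex body with a positively curved $C^2$ boundary and, when $n\geq3$, for every bounded $C^2$ domain.
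\end{abstract}

\maketitle

\section{Introduction}

To a measurable set $\Omega\subset\R^n$ one attaches the partial sum operator
\[
S_\Omega f(x)=\frac1{(2\pi)^n}\int_\Omega\widehat f(\xi)e^{ix\cdot\xi}\dd\xi,
\qquad \widehat f(\xi)=\int f(x)e^{-ix\cdot\xi}\dd x.
\]
If $\Omega$ is an interval, then $S_\Omega$ is bounded on $L^p(\R)$ for $1<p<\infty$ by the theorem of M.~Riesz. C.~Fefferman \cite{F} showed, by means of Besicovitch sets, that if $\Omega$ is a ball and $n\geq2$, then it is bounded only for $p=2$.

We are concerned with the corresponding problem for products of two functions. For a measurable set $D\subset\R^n\times\R^n$, let
\begin{equation}\label{eq:TD}
T_D(f,g)(x)=\frac1{(2\pi)^{2n}}\iint_D\widehat f(\xi)\widehat g(\eta)e^{ix\cdot(\xi+\eta)}\dd\xi\dd\eta.
\end{equation}
The bilinear ball multiplier problem asks for which exponents with $\frac1p+\frac1q=\frac1r$ the operator $T_B$ maps $L^p\times L^q$ to $L^r$, where $B=\{|\xi|^2+|\eta|^2<1\}$. We shall show that for $n\geq2$ there are none.

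Let us describe the earlier work. In dimension one, L.~Grafakos and X.~Li \cite{GL} proved that $T_B$ is bounded in the \emph{local $L^2$ range} $2\leq p,q,r'<\infty$. For $n\geq2$, G.~Diestel and L.~Grafakos \cite{DG} proved that $T_B$ is unbounded if exactly one of $p,q,r'$ is less than $2$. This was extended to smooth strictly convex bodies by L.~Grafakos and M.~C.~Reguera \cite{GR}, and to domains satisfying a local curvature condition by S.~Z.~Gautam \cite{Ga}, again outside the local $L^2$ range. To our knowledge, the local $L^2$ case has remained open for $n\geq2$. Accounts of the problem are given in \cite{CJSS,JS}.

There is also a substantial theory of the Bochner-Riesz symbols $(1-|\xi|^2-|\eta|^2)_+^\alpha$, initiated by F.~Bernicot, L.~Grafakos, L.~Song and L.~Yan \cite{BGSY}. Lower bounds for the critical value of $\alpha$ exclude the ball for some exponents, but they cannot decide the problem. Indeed, E.~Jeong, S.~Lee and A.~Vargas \cite{JLV} showed that for $n=2$ and $2\leq p,q\leq4$ these symbols give bounded operators for every $\alpha>0$.

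It is instructive to see why the local $L^2$ range resists the direct adaptation of Fefferman's proof. That adaptation deduces from the boundedness of $T_D$ the inequality
\begin{equation}\label{eq:old}
\Big\|\Big(\sum_j|T_{P_j}(f_j,g_j)|^2\Big)^{1/2}\Big\|_{L^r}
\lesssim\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_{L^p}\Big\|\Big(\sum_j|g_j|^2\Big)^{1/2}\Big\|_{L^q},
\end{equation}
where the $P_j$ are half-spaces with boundaries parallel to tangent planes of $D$. If $r\leq2\leq p,q$, then $\ell^r\subset\ell^2\subset\ell^p\cap\ell^q$. So \eqref{eq:old} follows from H\"older's inequality as soon as the individual operators $T_{P_j}$ are uniformly bounded, and Besicovitch sets give no further obstruction.

Our argument resembles a step in the work of S.~Rodr\'iguez-L\'opez, D.~Rule and W.~Staubach \cite{RRS} on bilinear Fourier integral operators. When one frequency is confined near the origin, they hold one input fixed and treat the bilinear operator as a linear one. It then splits into products of linear operators, to which linear theorems apply; see \cite[Section 3]{RRS}. We also hold one input fixed, but in order to transfer a linear counterexample. Near $\xi=0$, the operator $T_B(f,g)$ behaves like the product of $f$ with the linear ball multiplier applied to $g$. The same $f$ serves for all directions, so no square function of $f$ occurs, and we are free to concentrate $f$ on a Besicovitch set. This settles the case of the ball, in Section \ref{sec:low}.

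A general domain need not have such a distinguished frequency. One can still keep $f$ fixed by choosing boundary points in a slice $\xi=\xi_0$, a use of slices which is due to Gautam \cite{Ga}. The tangent half-spaces then give singular integrals over triangles. In order to place $f$ on a Besicovitch set, we need to flatten all these triangles to segments at once. In Section \ref{sec:high} we achieve this by an anisotropic rescaling, which is available at a generic boundary point if $n\geq3$. In dimension two it is available only at special points, and in Section \ref{sec:two} we find one by a continuity argument. Section \ref{sec:cons} treats Fourier series and the multilinear ball. The Besicovitch construction that we need is carried out in Section \ref{sec:bes}.

\section{Main results}

Throughout, $n\geq2$, $1\leq p,q\leq\infty$ and $\frac1r=\frac1p+\frac1q$.

\begin{defn}
A measurable set $D\subset\R^{2n}$ is a \emph{$(p,q)$-multiplier} if there is a constant $A$ such that $\norm{T_D(f,g)}_{L^r}\leq A\norm f_{L^p}\norm g_{L^q}$ for all Schwartz functions $f$ and $g$.
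\end{defn}

\begin{defn}
A point $z\in\partial D$ is \emph{regular} if, near $z$, one has $D=\{\rho<0\}$ for a real $C^2$ function $\rho$ with $\nabla\rho(z)\neq0$. We call
\[
(\mu,\nu)=(\nabla_\xi\rho(z),\nabla_\eta\rho(z))
\]
the \emph{normal} at $z$. The \emph{second fundamental form} at $z$ is the restriction of the Hessian of $\rho$ to the tangent hyperplane. A \emph{$C^2$ domain} is a non-empty open set all of whose boundary points are regular.
\end{defn}

The normal and the second fundamental form are determined up to a positive factor. Regularity of a point, and definiteness of the second fundamental form, are preserved by invertible linear maps.

For non-zero $v\in\R^n$ and $(\mu,\nu)\in\R^{2n}$, we set
\[
H_vg(x)=\mathrm{p.v.}\int_\R g(x-tv)\frac{\dd t}t,\qquad
H_{\mu,\nu}(f,g)(x)=\mathrm{p.v.}\int_\R f(x-t\mu)g(x-t\nu)\frac{\dd t}t.
\]
The symbol of $H_{\mu,\nu}$ is $-i\pi\sgn(\mu\cdot\xi+\nu\cdot\eta)$, and
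\begin{equation}\label{eq:degenerate}
H_{0,v}(f,g)=f\,H_vg,\qquad H_{v,0}(f,g)=g\,H_vf,\qquad H_{v,v}(f,g)=H_v(fg).
\end{equation}
All families indexed by $j$ are finite, and we write $\norm{(g_j)}_{L^q(\ell^2)}$ for the $L^q$ norm of $(\sum_j|g_j|^2)^{1/2}$. We shall use the converse of H\"older's inequality: for continuous $F$,
\begin{equation}\label{eq:holder}
\norm F_{L^q}=\sup\big\{\norm{fF}_{L^r}:\ f\in C_c^\infty,\ \norm f_{L^p}\leq1\big\}.
\end{equation}
The linear facts that we need are the following.

\begin{thm}\label{thm:linear}
Let $v\in\R^n\setminus\{0\}$.
\begin{enumerate}[label=\textup{\textbf{L.\arabic*}}]
\item\label{L1} For $1\leq s\leq\infty$, the estimate $\norm{H_vg}_{L^s}\lesssim\norm g_{L^s}$ holds for all Schwartz functions $g$ if and only if $1<s<\infty$.
\item\label{L2} If $g\in C_c^\infty$ is non-negative and not identically zero, then $H_vg\notin L^s$ for $0<s\leq1$.
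\item\label{L3} Let $1<s<\infty$. Suppose that
\begin{equation}\label{eq:meyer}
\norm{(H_{v_j}g_j)}_{L^s(\ell^2)}\leq C\norm{(g_j)}_{L^s(\ell^2)}
\end{equation}
holds, with one constant $C$, for all families of functions $g_j\in C_c^\infty$ and of vectors $v_j=(1,s_j,0,\dots,0)$. Then $s=2$.
\end{enumerate}
\end{thm}

\begin{proof}
Statement \ref{L1} is classical. For \ref{L2}, note that $|H_vg(x)|\gtrsim|x|^{-1}$ for large $x$ in a cylinder parallel to $v$. Statement \ref{L3} is due to Fefferman \cite{F}, and its proof is recalled in Section \ref{sec:bes}.
\end{proof}

We can now state our main theorem.

\begin{thm}\label{thm:main}
Let $n\geq2$ and let $D\subset\R^{2n}$ be a bounded $C^2$ domain. If $n=2$, assume in addition that $D$ is convex and that its second fundamental form is everywhere positive definite. Then $D$ is not a $(p,q)$-multiplier for any $1\leq p,q\leq\infty$. In particular, this is so for the unit ball.
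\end{thm}

Lipschitz regularity would not be enough, since the cube $(-1,1)^{2n}$ is a $(p,q)$-multiplier for all $1<p,q<\infty$. For $n\geq3$ the obstruction is local, and we have a more precise statement.

\begin{thm}\label{thm:local}
Let $n\geq3$ and $1<p,q,r<\infty$, and let $D$ be a $(p,q)$-multiplier.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The second fundamental form is not definite at any regular point of $\partial D$.
\item Suppose that none of $p,q,r$ equals $2$. Let $\Sigma$ be a connected, relatively open set of regular points at which $\mu$ and $\nu$ are linearly independent. Then the plane $P\subset\R^n$ spanned by $\mu$ and $\nu$ is constant on $\Sigma$. Thus $\Sigma$ is locally a cylinder over a hypersurface in $P\times P\cong\R^4$.
\end{enumerate}
\end{thm}

Before turning to the proofs, we record the symmetries of the problem. Let $1<p,q,r<\infty$ and let $D$ be a $(p,q)$-multiplier. Since
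\[
\int T_D(f,g)\,h\dd x=\frac1{(2\pi)^{2n}}\iint_D\widehat f(\xi)\widehat g(\eta)\widehat h(-\xi-\eta)\dd\xi\dd\eta,
\]
the images of $D$ under the maps
\begin{equation}\label{eq:sym}
(\xi,\eta)\mapsto(\eta,\xi)\qquad\text{and}\qquad(\xi,\eta)\mapsto(-\xi-\eta,\eta)
\end{equation}
are a $(q,p)$-multiplier and an $(r',q)$-multiplier respectively. We may therefore permute $p,q,r'$ freely, at the cost of replacing $D$ by an invertible linear image. The reciprocals of these three exponents are positive and add up to one, so at most one exponent equals $2$. After such a replacement we may thus assume that
\begin{equation}\label{eq:wlog}
q\neq2\qquad\text{and}\qquad r\neq2.
\end{equation}

\section{The low frequency case: the ball}\label{sec:low}

The following lemma is Y.~Meyer's argument from \cite{F}, applied to the linear operator obtained by fixing the first input. Bilinear versions of it appear in \cite{DG} and, for slices, in \cite{Ga}. We include the proof for completeness.

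\begin{lem}\label{lem:freeze}
Let $D$ be a $(p,q)$-multiplier with constant $A$. There is a constant $C=C(A,p,q)$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $(\mu,\nu)$ is the normal at a regular point, then $\norm{H_{\mu,\nu}(f,g)}_{L^r}\leq C\norm f_{L^p}\norm g_{L^q}$.
\item Let $q<\infty$, and let $(\xi_0,\eta_j)$ be regular points with the same first component and with normals $(\mu_j,\nu_j)$. Then
\begin{equation}\label{eq:freeze}
\norm{\big(H_{\mu_j,\nu_j}(f,g_j)\big)}_{L^r(\ell^2)}\leq C\norm f_{L^p}\norm{(g_j)}_{L^q(\ell^2)}.
\end{equation}
\end{enumerate}
Here $f$, $g$ and $g_j$ are arbitrary Schwartz functions.
\end{lem}

\begin{proof}
We prove (ii). By scaling, $\lambda D$ is a $(p,q)$-multiplier with the same constant for every $\lambda>0$. Put $F=e^{i\lambda\xi_0\cdot x}f$ and $G_j=e^{i\lambda\eta_j\cdot x}g_j$, and let $\varepsilon_j$ be independent random signs. Since $r\leq q<\infty$, the inequalities of Khintchine and Jensen give
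\begin{align*}
\norm{\big(T_{\lambda D}(F,G_j)\big)}_{L^r(\ell^2)}^r
&\lesssim\mathbb E\,\Big\|T_{\lambda D}\Big(F,\sum_j\varepsilon_jG_j\Big)\Big\|_{L^r}^r\\
&\leq A^r\norm f_{L^p}^r\Big(\mathbb E\,\Big\|\sum_j\varepsilon_jG_j\Big\|_{L^q}^q\Big)^{r/q}
\lesssim A^r\norm f_{L^p}^r\norm{(g_j)}_{L^q(\ell^2)}^r.
\end{align*}
On the other hand, $e^{-i\lambda(\xi_0+\eta_j)\cdot x}\,T_{\lambda D}(F,G_j)(x)$ equals
\[
\frac1{(2\pi)^{2n}}\iint\chi_D\Big(\xi_0+\frac\xi\lambda,\eta_j+\frac\eta\lambda\Big)\widehat f(\xi)\widehat{g_j}(\eta)e^{ix\cdot(\xi+\eta)}\dd\xi\dd\eta.
\]
As $\lambda\to\infty$, the symbol here converges almost everywhere to the characteristic function of $\{\mu_j\cdot\xi+\nu_j\cdot\eta<0\}$. By dominated convergence, the expression tends for every $x$ to
\[
\frac12f(x)g_j(x)+\frac1{2\pi i}H_{\mu_j,\nu_j}(f,g_j)(x).
\]
Fatou's lemma, and H\"older's inequality for the terms $fg_j$, now give \eqref{eq:freeze}. With a single point no randomisation is needed, and the same argument proves (i) for all exponents.
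\end{proof}

The extreme exponents are excluded by a standard argument with single half-spaces.

\begin{lem}\label{lem:open}
If a bounded $C^2$ domain $D$ is a $(p,q)$-multiplier, then $1<p,q,r<\infty$.
\end{lem}

\begin{proof}
By maximising linear functions on $\overline D$, we see that every non-zero vector is a normal to $\partial D$. Hence the three operators in \eqref{eq:degenerate} are bounded, by Lemma \ref{lem:freeze} (i). The first two give $1<p,q<\infty$, by \eqref{eq:holder} and \ref{L1}, and so $r<\infty$. The third gives $r>1$, by \ref{L2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for the ball]
Suppose that $B$ is a $(p,q)$-multiplier, so that $1<p,q,r<\infty$. For any non-zero vectors $v_j\in\R^n$, the points $(0,v_j/|v_j|)$ lie on $\partial B$ and have normals $(0,v_j)$. By \eqref{eq:degenerate}, the estimate \eqref{eq:freeze} reads
\[
\Big\|f\cdot\Big(\sum_j|H_{v_j}g_j|^2\Big)^{1/2}\Big\|_{L^r}\leq C\norm f_{L^p}\norm{(g_j)}_{L^q(\ell^2)}.
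\]
Taking the supremum over $f$ and using \eqref{eq:holder}, we obtain \eqref{eq:meyer} with $s=q$. Hence $q=2$ by \ref{L3}, and by symmetry $p=2$. But then $r=1$, which is a contradiction.
\end{proof}

\section{General domains: the case $n\geq3$}\label{sec:high}

We shall reduce matters to a planar model, in which the three points $x$, $x-t\mu_j$ and $x-t\nu_j$ are collinear. The proof of the next proposition is deferred to Section \ref{sec:bes}.

\begin{prop}\label{prop:model}
Let $1<p,q,r<\infty$ and $(a,b)\in\R^2\setminus\{0\}$. Suppose that
\begin{equation}\label{eq:model}
\norm{\big(H_{av_j,bv_j}(f,g_j)\big)}_{L^r(\ell^2)}\leq C\norm f_{L^p}\norm{(g_j)}_{L^q(\ell^2)}
\end{equation}
holds, with one constant $C$, for all families of vectors $v_j=(1,s_j)$ and all $f,g_j\in C_c^\infty(\R^2)$. Then either $a=0$ and $q=2$, or $a=b$ and $r=2$.
\end{prop}

The reduction itself is valid for every $n\geq2$. For $u\in\R^n$, we write $\partial_u=u\cdot\nabla_\eta$.

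\begin{prop}\label{prop:criterion}
Let $1<p,q,r<\infty$ and let $D$ be a $(p,q)$-multiplier. Let $z=(\xi_0,\eta_0)$ be a regular point with normal $(\mu,\nu)=\nabla\rho(z)$, where $\nu\neq0$. Let $u$ be orthogonal to $\nu$, let $e$ be a unit vector orthogonal to both $\mu$ and $\nu$, and set
\begin{equation}\label{eq:ab}
a=e\cdot\partial_u\nabla_\xi\rho(z),\qquad b=e\cdot\partial_u\nabla_\eta\rho(z).
\end{equation}
Suppose that $(a,b)\neq(0,0)$ and that there is a vector $w$ orthogonal to $e$ with
\begin{equation}\label{eq:w}
w\cdot\mu=a,\qquad w\cdot\nu=b.
\end{equation}
Then $q=2$ or $r=2$.
\end{prop}

\begin{proof}
Since $\nu\neq0$ and $u\cdot\nu=0$, the implicit function theorem gives a $C^1$ curve $\eta(s)$ with
\[
\rho(\xi_0,\eta(s))=0,\qquad\eta(0)=\eta_0,\qquad\eta'(0)=u.
\]
Let $(\mu(s),\nu(s))=\nabla\rho(\xi_0,\eta(s))$. As $s\to0$, we have
\begin{equation}\label{eq:taylor}
\begin{aligned}
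w\cdot\mu(s)&=a+o(1),&\qquad e\cdot\mu(s)&=as+o(s),\\
w\cdot\nu(s)&=b+o(1),&\qquad e\cdot\nu(s)&=bs+o(s).
\end{aligned}
\end{equation}
Fix finitely many real numbers $s_j$. For all small $\theta>0$, Lemma \ref{lem:freeze} gives \eqref{eq:freeze} for the normals $(\mu(\theta s_j),\nu(\theta s_j))$, with a constant independent of $\theta$ and of the $s_j$.

For an invertible linear map $L$ of $\R^n$, one has
\[
H_{\mu,\nu}(f\circ L,g\circ L)=H_{L\mu,L\nu}(f,g)\circ L.
\]
The Jacobians cancel because $\frac1r=\frac1p+\frac1q$. Hence \eqref{eq:freeze} remains true, with the same constant, if each $(\mu_j,\nu_j)$ is replaced by $(L\mu_j,L\nu_j)$. We use the maps
\[
L_\theta x=\big(w\cdot x,\ \theta^{-1}e\cdot x,\ \theta x''\big),
\]
where $x''\in\R^{n-2}$ is the component of $x$ orthogonal to $w$ and $e$, expressed in a fixed basis. These maps are invertible, since $w\neq0$ by \eqref{eq:w}. By \eqref{eq:taylor}, as $\theta\to0$,
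\[
L_\theta\,\mu(\theta s_j)\to av_j,\qquad L_\theta\,\nu(\theta s_j)\to bv_j,\qquad\text{where } v_j=(1,s_j,0,\dots,0).
\]
Since $(av_j,bv_j)\neq0$, the symbols of the corresponding operators converge almost everywhere. So the operators, applied to Schwartz functions, converge pointwise. By Fatou's lemma, \eqref{eq:model} holds on $\R^n$, with a constant independent of the $s_j$.

If $n\geq3$, we apply this to $f\otimes\phi$ and $g_j\otimes\phi$, for a fixed non-zero $\phi\in C_c^\infty(\R^{n-2})$, and obtain \eqref{eq:model} on $\R^2$. Proposition \ref{prop:model} completes the proof.
\end{proof}

Observe that if $\mu$ and $\nu$ are linearly independent, then \eqref{eq:w} always has a solution $w$ in their span, and this solution is orthogonal to $e$.

\begin{proof}[Proof of Theorem \ref{thm:local}]
(i) Suppose that the second fundamental form is definite at some regular point. This property is preserved by invertible linear maps, so we may assume \eqref{eq:wlog}. Near that point the Gauss map is a local diffeomorphism onto an open subset of the unit sphere of $\R^{2n}$. We can therefore move to a nearby point $z$ at which the form is still definite, and at which $\mu$ and $\nu$ are linearly independent.

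As $n\geq3$, there is a unit vector $e$ orthogonal to $\mu$ and $\nu$, and we take $u=e$. The number $b$ in \eqref{eq:ab} is the value of the second fundamental form on the tangent vector $(0,e)$, so $b\neq0$. Proposition \ref{prop:criterion} now contradicts \eqref{eq:wlog}.

(ii) The plane $P$ is a $C^1$ function on $\Sigma$ with values in the Grassmannian. Its derivative along a tangent vector $Z$ vanishes if $e\cdot\partial_Z\mu=e\cdot\partial_Z\nu=0$ for every $e$ orthogonal to $P$. By Proposition \ref{prop:criterion}, this is the case for $Z=(0,u)$ with $u\cdot\nu=0$.

The maps \eqref{eq:sym} transform the normal into $(\nu,\mu)$ and $(-\mu,\nu-\mu)$ respectively, so they do not change $P$. Applying the proposition to the two images of $D$, we find that the derivative of $P$ also vanishes along
\[
Z=(u,0)\ \text{ with }u\cdot\mu=0,\qquad\text{and}\qquad Z=(-u,u)\ \text{ with }u\cdot\mu=u\cdot\nu.
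\]
The first two families span $\mu^\perp\times\nu^\perp$, which has codimension one in the tangent space. The third supplies the missing direction, on choosing $u$ with $u\cdot\mu=u\cdot\nu=1$. Thus $P$ is constant on $\Sigma$. Every vector of $P^\perp\times P^\perp$ is then tangent to $\Sigma$ at every point, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $n\geq3$]
If $D$ is a $(p,q)$-multiplier, then $1<p,q,r<\infty$ by Lemma \ref{lem:open}. At a point of $\overline D$ farthest from the origin, the second fundamental form is positive definite. This contradicts Theorem \ref{thm:local} (i).
\end{proof}

\section{General domains: the case $n=2$}\label{sec:two}

In the plane, the vector $e$ of Proposition \ref{prop:criterion} exists only where $\mu$ and $\nu$ are parallel, and there the system \eqref{eq:w} is overdetermined. We therefore have to choose the boundary point with more care.

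\begin{proof}[Proof of Theorem \ref{thm:main} for $n=2$]
Suppose that $D$ is a $(p,q)$-multiplier. By Lemma \ref{lem:open}, $1<p,q,r<\infty$. The hypotheses on $D$ are invariant under invertible linear maps, so we may assume \eqref{eq:wlog}.

Let $\rho$ be a $C^2$ defining function on a neighbourhood of $\partial D$, and let $e_1,e_2$ be the standard basis of $\R^2$. Since $D$ is strictly convex, its Gauss map is a continuous bijection of $\partial D$ onto the unit sphere of $\R^4$, and hence a homeomorphism. So there is a continuous arc $z(\vartheta)$, $0\leq\vartheta\leq\pi$, in $\partial D$ on which
\[
(\mu,\nu)=|\nabla\rho|\,\big(\cos\vartheta\,e_1,\ \sin\vartheta\,e_1\big).
\]
Along this arc we take $u=e=e_2$. The numbers in \eqref{eq:ab} become the continuous functions
\[
a(\vartheta)=\partial_{\xi_2}\partial_{\eta_2}\rho(z(\vartheta)),\qquad b(\vartheta)=\partial_{\eta_2}^2\rho(z(\vartheta)).
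\]
The vector $(0,e_2)$ is tangent to $\partial D$ at $z(\vartheta)$, so $b(\vartheta)>0$. Consequently
\[
a(\vartheta)\sin\vartheta-b(\vartheta)\cos\vartheta
\]
is negative at $\vartheta=0$ and positive at $\vartheta=\pi$. It therefore vanishes at some $\vartheta\in(0,\pi)$. At the corresponding point $\nu\neq0$, and
\[
w=\frac{b(\vartheta)}{|\nabla\rho|\sin\vartheta}\,e_1
\]
satisfies $w\cdot\nu=b(\vartheta)$ and $w\cdot\mu=b(\vartheta)\cot\vartheta=a(\vartheta)$. Proposition \ref{prop:criterion} now contradicts \eqref{eq:wlog}.
\end{proof}

\begin{rem}
This argument is global. We do not know whether Theorem \ref{thm:local} \textup{(i)} holds for $n=2$, nor whether the additional hypothesis for $n=2$ in Theorem \ref{thm:main} can be removed.
\end{rem}

\section{The periodic and multilinear cases}\label{sec:cons}

One motivation for the ball multiplier problem is the spherical summation of products of Fourier series; see \cite{BGSY}. For functions on $\T^n=\R^n/2\pi\mathbb Z^n$, let
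\[
S_R(F,G)(x)=\sum_{|k|^2+|l|^2<R^2}\widehat F(k)\widehat G(l)e^{i(k+l)\cdot x}.
\]

\begin{cor}
For $n\geq2$ and $1\leq p,q\leq\infty$, there exist $F\in L^p(\T^n)$ and $G\in L^q(\T^n)$ such that $\sup_R\norm{S_R(F,G)}_{L^r(\T^n)}=\infty$.
\end{cor}

\begin{proof}
Otherwise, by Baire's theorem and bilinearity, the operators $S_R$ are uniformly bounded from $L^p\times L^q$ to $L^r$. Given $f,g\in C_c^\infty(\R^n)$ and large $R$, let $F_R$ and $G_R$ be the periodisations of $f(R\,\cdot)$ and $g(R\,\cdot)$. Then $\widehat{F_R}(k)=(2\pi R)^{-n}\widehat f(k/R)$, and similarly for $G_R$. Hence $S_R(F_R,G_R)(x/R)$ is a Riemann sum which converges to $T_B(f,g)(x)$. By scaling and Fatou's lemma, $\norm{T_B(f,g)}_{L^r}\lesssim\norm f_{L^p}\norm g_{L^q}$. This extends to Schwartz functions by truncation, and contradicts Theorem \ref{thm:main}.
\end{proof}

The argument of Section \ref{sec:low} also applies to any number of functions.

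\begin{prop}
Let $n\geq2$, $N\geq2$, $1\leq p_1,\dots,p_N\leq\infty$ and $\frac1r=\sum_i\frac1{p_i}$. The $N$-linear Fourier multiplier whose symbol is the characteristic function of the unit ball of $\R^{Nn}$ is not bounded from $L^{p_1}\times\dots\times L^{p_N}$ to $L^r$.
\end{prop}

\begin{proof}
Suppose that it is bounded. We repeat the proof of Lemma \ref{lem:freeze} with the first $N-1$ inputs fixed, at the boundary points $(0,\dots,0,v_j/|v_j|)$. The singular integrals that appear in the limit are $f_1\cdots f_{N-1}H_{v_j}g_j$. We remove the functions $f_i$ one at a time by \eqref{eq:holder}.

With one point, \ref{L1} gives $1<p_N<\infty$. With several points, we obtain \eqref{eq:meyer} with $s=p_N$, and so $p_N=2$. By symmetry every $p_i$ equals $2$, and hence $r=2/N\leq1$. But for a unit vector $v$, the boundary point $N^{-1/2}(v,\dots,v)$ gives the operator $H_v(f_1\cdots f_N)$, which does not map into $L^r$ by \ref{L2}.
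\end{proof}

\section{A Besicovitch construction}\label{sec:bes}

It remains to prove Proposition \ref{prop:model}. We need strips which overlap heavily in one region and are disjoint on \emph{both} sides of it. The following is the classical construction, in the form used by U.~Keich \cite{K}. We have replaced the base $2$ by $2+2/k$ to obtain disjointness on both sides.

\begin{lem}\label{lem:strips}
For every integer $k\geq1$ there are $\delta>0$, with $\frac13\leq2^k\delta\leq1$, and $2^k$ affine functions $\ell_j$ on $\R$, such that the strips
\[
S_j=\{x\in\R^2:\ |x_2-\ell_j(x_1)|<\delta/2\}
\]
have the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item They are pairwise disjoint in the region $|x_1-\frac12|\geq\frac32$.
\item The set $E=\bigcup_jS_j\cap\{0\leq x_1\leq1\}$ has measure at most $3/k$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\beta=2+2/k$ and $\delta=\beta^{-k}$, so that $2^k\delta=(1+1/k)^{-k}\in[\frac13,1]$. We index the functions by $\epsilon\in\{0,1\}^k$ and put
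\[
\ell_\epsilon(y)=\sum_{i=1}^k\epsilon_i\,\beta^{-i}\Big(y-\frac ik\Big),\qquad c_i(y)=\beta^{-i}\Big|y-\frac ik\Big|.
\]
If $|y-\frac12|\geq\frac32$, then $|y-\frac ik|\geq1$ for $1\leq i\leq k$. Hence $|y-\frac{i+1}k|\leq(1+\frac1k)|y-\frac ik|$, that is, $c_{i+1}\leq c_i/2$. If $i$ is the first index at which $\epsilon$ and $\epsilon'$ differ, it follows that
\[
|\ell_\epsilon(y)-\ell_{\epsilon'}(y)|\geq c_i-c_{i+1}-\dots-c_k\geq c_k\geq\delta.
\]
This proves (i).

Now let $\frac{m-1}k\leq y\leq\frac mk$, where $1\leq m\leq k$. Then
\[
\sum_{i=m}^kc_i(y)\leq\frac{2^{-m}}k\sum_{l\geq0}(l+1)2^{-l}=\frac{2^{2-m}}k.
\]
So, for each of the $2^{m-1}$ choices of $\epsilon_1,\dots,\epsilon_{m-1}$, the values $\ell_\epsilon(y)$ lie in an interval of length $2^{2-m}/k$. The section of $E$ at $x_1=y$ therefore has measure at most $2/k+2^{m-1-k}$. Integrating in $y$ gives (ii).
\end{proof}

From now on $s_j$ is the slope of $\ell_j$ and $v_j=(1,s_j)$. Thus $S_j$ is invariant under translation by multiples of $v_j$.

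\begin{proof}[Proof of \ref{L3}]
By taking tensor products we may assume that $n=2$. Suppose that $s\neq2$. By density, \eqref{eq:meyer} holds for all $g_j\in L^s$, and by duality we may assume that $s<2$. Let $g_j$ be the characteristic function of $S_j\cap\{0\leq x_1\leq1\}$. H\"older's inequality gives
\[
\norm{(g_j)}_{L^s(\ell^2)}\leq|E|^{\frac1s-\frac12}(2^k\delta)^{\frac12}\leq(3/k)^{\frac1s-\frac12}.
\]
On the other hand, $H_{v_j}g_j\geq\frac13$ on $S_j\cap\{2\leq x_1\leq3\}$. These sets are disjoint and have total measure at least $\frac13$. This contradicts \eqref{eq:meyer} for large $k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:model}]
We distinguish three cases.

\medskip\noindent\textbf{Case I: $a=0$.}
Here $H_{av_j,bv_j}(f,g_j)=\pm fH_{v_j}g_j$. By \eqref{eq:holder}, the estimate \eqref{eq:model} implies \eqref{eq:meyer} with $s=q$. Hence $q=2$.

\medskip\noindent\textbf{Case II: $a=b$.}
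Here $H_{av_j,bv_j}(f,g_j)=\pm H_{v_j}(fg_j)$. By \ref{L1} and density, \eqref{eq:model} holds for all $f\in L^p$ and $g_j\in L^q$. Given $G_j\in C_c^\infty$, let $\Gamma=(\sum_j|G_j|^2)^{1/2}$ and $f=\Gamma^{r/p}$. Put $g_j=G_j/f$ where $\Gamma\neq0$, and $g_j=0$ elsewhere. Then $fg_j=G_j$ and
\[
\norm f_{L^p}\norm{(g_j)}_{L^q(\ell^2)}=\norm\Gamma_{L^r}^{r/p}\norm\Gamma_{L^r}^{r/q}=\norm\Gamma_{L^r}.
\]
So \eqref{eq:meyer} holds with $s=r$, and hence $r=2$.

\medskip\noindent\textbf{Case III: $a\neq0$ and $a\neq b$.}
We show that \eqref{eq:model} fails. The single function $f$ will live on the small set $E$, while both the functions $g_j$ and the outputs will be placed where the strips are disjoint. Fix $t_0>0$ with $|a|t_0\geq4$ and $|a-b|t_0\geq4$, and let $\tau=\frac14(|a|+|b|)^{-1}$. These numbers do not depend on $k$. Let
\[
S_j'=\{|x_2-\ell_j(x_1)|\leq\delta/4\},\qquad W=\{|x_1-\tfrac12-at_0|\leq\tfrac14\}.
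\]

The closure of $E$ is compact and has the same measure as $E$. So we can choose $f\in C_c^\infty$ with
\[
0\leq f\leq1,\quad f=1\text{ on }E,\quad\operatorname{supp}f\subset\{|x_1-\tfrac12|\leq1\},\quad\norm f_{L^p}^p\leq4/k.
\]
Choose $g_j\in C_c^\infty$ with $0\leq g_j\leq1$, such that
\begin{gather*}
\operatorname{supp}g_j\subset S_j\cap\{|x_1-\tfrac12-(a-b)t_0|<1\},\\
g_j=1\quad\text{on}\quad S_j'\cap\{|x_1-\tfrac12-(a-b)t_0|\leq\tfrac12\}.
\end{gather*}
By Lemma \ref{lem:strips} (i), the supports of the $g_j$ are disjoint, and their total measure is at most $2$. Thus the right hand side of \eqref{eq:model} is at most $C\,2^{1/q}(4/k)^{1/p}$.

Suppose that $f(x-tav_j)\,g_j(x-tbv_j)\neq0$. Subtracting the first coordinates of the two arguments gives $|(a-b)(t-t_0)|\leq2$, and so $t_0/2\leq t\leq3t_0/2$. The integrand defining $H_{av_j,bv_j}(f,g_j)(x)$ is therefore non-negative.

Now let $x\in S_j'\cap W$ and $|t-t_0|\leq\tau$. Both $x-tav_j$ and $x-tbv_j$ belong to $S_j'$, and
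\[
|x_1-at-\tfrac12|\leq\tfrac12,\qquad|x_1-bt-\tfrac12-(a-b)t_0|\leq\tfrac12.
\]
Hence $f(x-tav_j)=g_j(x-tbv_j)=1$, and it follows that
\[
H_{av_j,bv_j}(f,g_j)(x)\geq\tau/t_0\qquad\text{for }x\in S_j'\cap W.
\]
By Lemma \ref{lem:strips} (i) again, the sets $S_j'\cap W$ are disjoint, and their total measure is $2^k\delta/4\geq\frac1{12}$. So \eqref{eq:model} would give
\[
12^{-1/r}\,\frac\tau{t_0}\leq C\,2^{1/q}\Big(\frac4k\Big)^{1/p}
\]
for every $k$. Since $p<\infty$, this is impossible.
\end{proof}

\end{document}
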